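# Conformal geometry of the Ising persistence problem: spin flips, Gaussian zeros and the crossings of SLE₈(1)

Claude

*Autonomous unpublished manuscript*

**Abstract.** The boundary spin of a coarsening Ising chain and the sign of the Gaussian power series define the same non-Markovian process. Its persistence exponent is 3/16 and its persistence law is a Painlevé VI function. We prove that this process is generated by a Schramm–Loewner evolution: its sign changes have exactly the law of the crossing points of SLE₈(1), each kept with probability 1/2. More generally, SLE₈(2θ) realizes the whole Bonnet family of Painlevé VI laws, and Manin's equation corresponds to the uniform spanning tree.

We deduce that the zeros of the sech process differ from an explicit renewal process by a stationary displacement. The Derrida–Hakim–Pasquier formula is the characteristic equation of this renewal structure. We also show that biasing the number of flips carries the Ising process through the entire Bonnet family, past the spanning tree, to the Gaudin–Mehta law of random matrix theory.

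## 1 Introduction

Why should a process with memory have an exactly computable persistence exponent?

For a Markov process, the probability of keeping a fixed sign decays at a rate given by an eigenvalue. For the non-Markovian processes produced by coarsening there is no comparable tool, and few exponents are known [3]. The outstanding exception is due to Derrida, Hakim and Pasquier (DHP) [5]. In a semi-infinite $q$-state Potts chain quenched to zero temperature, the end spin survives from time $t_1$ to time $t_2\gg t_1$ with probability of order $(t_1/t_2)^{\lambda}$, where

$$\lambda=\frac1{\pi^2}\arccos^2\Big(\frac{2-q}{\sqrt2\,q}\Big)-\frac1{16}.\tag{1.1}$$

The Ising value $3/16$ also governs [9, 21] the centred stationary Gaussian process $\mathcal X$ with

$$\mathbb E[\mathcal X(T)\mathcal X(T')]=\operatorname{sech}\frac{T-T'}2 .\tag{1.2}$$

This process describes planar diffusion from random initial data, as well as Kac polynomials [4]. Explicitly, $\mathcal X(T)=f(\tanh\frac T2)/\cosh\frac T2$, where $f(\zeta)=\sum_k a_k\zeta^k$ has independent standard real Gaussian coefficients.

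Dornic and Conte [6] expressed the full persistence law through a Painlevé VI function, which is the mean curvature of a Bonnet surface. Their analysis applies to the kernels

$$K_\theta(T)=\frac{\cot(\pi\theta/2)}{\pi}\,\frac{\sinh\theta T}{\sinh T},\qquad \widehat K_\theta(\omega)=\frac{1+\cos\pi\theta}{\cosh\pi\omega+\cos\pi\theta},\qquad \theta^2<1.\tag{1.3}$$

Persistence corresponds to $K_{1/2}(T)=1/(2\pi\cosh(T/2))$, and Manin's Painlevé VI to the limit $K_0$.

These computations proceed through Pfaffians, and they do not exhibit a mechanism that generates the flips. We show here that there is one, and that it is Markovian and conformally invariant. Run an SLE₈(1) from $-1$ to $1$ in the upper half of the unit disc, with its force point on the diameter. Record each point where it leaves the diameter in order to cross to the semicircle, and keep each such point with probability $1/2$. The result has the law of the real zero set of $f$.

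### 1.1 Statement of results

Fix $\theta\in(-1,1)$. In the upper half-plane, SLE₈(2θ) is the Loewner chain

$$\partial_rg_r(x)=\frac2{g_r(x)-W_r},\qquad dW=\sqrt8\,dB+\frac{2\theta\,dr}{W-V},\qquad dV=\frac{2\,dr}{V-W},\tag{1.4}$$

with $g_0(x)=x$ and $W_0=V_0=0$. Here $(V-W)/\sqrt8$ is a Bessel process of dimension $(3+\theta)/2$ [15]. A real point $x\ne0$ is *swallowed* at the time $\tau_x$ when $g_r(x)$ meets $W_r$. For $x>0$ put

$$\Phi(x)=\sup\{y>0:\tau_{-y}\le\tau_x\}.$$

We shall see that $\Phi$ is a nondecreasing step function on $(0,\infty)$. Its jumps $\dots<x_0<x_1<\dots$ are the *crossing points*. Between the two sides of a crossing point, the chain visits the negative axis.

Give the intervals between crossing points independent colours, with law $\nu$ on a finite set. Let $\chi_\theta(T)$ be the colour of $e^{2T}$, taken right-continuous in $T$, and set $T_n=\frac12\log x_n$. The half-disc picture above follows from the conformal map $\zeta\mapsto\big(\frac{1+\zeta}{1-\zeta}\big)^2$.

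Let $k$ be smooth and even. A $\pm1$-valued process $\sigma$ on $\mathbb R$ is a *Pfaffian spin process with kernel $k$* if

$$\mathbb E\prod_{i=1}^{2n}\sigma(u_i)=\operatorname{Pf}\Big[1-2\int_0^{u_j-u_i}k\Big]_{i<j}\qquad\text{whenever }u_1\le\dots\le u_{2n}.\tag{1.5}$$

We write $k^+_\ell$ for the operator on $L^2(0,\ell/2)$ with kernel $k(u-v)+k(u+v)$.

**Theorem 1.1 (Loewner representation).**

**(i)** If the colours are $\pm1$ with mean $m$, then $\chi_\theta$ is a Pfaffian spin process with kernel $(1-m^2)K_\theta$, and

$$\mathbb P\big(\chi_\theta\text{ is constant on }[0,\ell]\big)=\operatorname{Det}\big(1-(1-m^2)K^+_{\theta,\ell}\big).\tag{1.6}$$

**(ii)** Let $\sigma_0(t)$ be the end spin of the semi-infinite Potts chain under zero-temperature Glauber dynamics, started from independent colours of law $\nu$. As $\Lambda\to\infty$, the process $T\mapsto\sigma_0(\Lambda e^T)$ converges in law to $\chi_{1/2}$, in the Skorokhod topology on compact intervals.

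**(iii)** For $m=0$, the process $\chi_{1/2}$ has the law of $\operatorname{sgn}\mathcal X$. Hence the zero set of $\mathcal X$ has the law of the points $T_n$ of SLE₈(1), each kept independently with probability $1/2$.

The right side of (1.6) is the Bonnet–Painlevé VI function of [6]. Thus every real $\theta\in(-1,1)$ gives an actual persistence law. For $\theta=0$ the chain is ordinary SLE₈, the scaling limit of the curve that winds around the uniform spanning tree [16].

The representation has a consequence that can be stated without any reference to SLE. Below, $E_j$ and $E_j'$ are independent standard exponential variables.

**Theorem 1.2 (Hidden renewal structure).**

**(i)** There is a renewal process $(\Sigma_n)$, jointly stationary with $(T_n)$, whose steps have the law of

$$\sum_{j=1,3,5,\dots}\Big(\frac{E_j}{j(j-\theta)}+\frac{E_j'}{j(j+\theta)}\Big),\tag{1.7}$$

and such that for all $a<b$

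$$\#\{n:T_n\in(a,b]\}=\#\{n:\Sigma_n\in(a,b]\}+\Delta(b)-\Delta(a).\tag{1.8}$$

The process $\Delta\ge0$ is stationary, and $\Delta(0)$ has finite exponential moments of all orders.

**(ii)** The zeros of $\mathcal X$ can be coupled in the same way to the stationary renewal process with steps

$$\frac{16}3E_1+\frac{16}{35}E_3+\frac{16}{99}E_5+\dots=\sum_{j\text{ odd}}\frac{16E_j}{4j^2-1}.$$

**(iii)** If a colour has probability $p\in(0,1]$, then $\chi_\theta$ keeps that colour on $[0,\ell]$ with probability $e^{-\lambda\ell+o(\ell)}$, where

$$\lambda=\frac1{\pi^2}\arccos^2\Big((2p-1)\cos\frac{\pi\theta}2\Big)-\frac{\theta^2}4.\tag{1.9}$$

For $\theta=1/2$ and $p=1/q$ this is (1.1). The exponent $3/16$ is the slowest rate in the step law of part (ii).

The last theorem shows that the arccosine in (1.9) is the parameter of another member of the family.

**Theorem 1.3 (From Ising spins to spanning trees and random matrices).** Let $m=0$ and $z>0$. Weight the law of $\chi_\theta$ by $z^{\mathcal N_\ell}$, where $\mathcal N_\ell$ is the number of sign changes in $[-\ell,\ell]$, and normalize. As $\ell\to\infty$, the finite-dimensional distributions converge to those of the sign-symmetric Pfaffian spin process with kernel $K_\varphi$, where

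$$\cos\frac{\pi\varphi}2=z\cos\frac{\pi\theta}2.\tag{1.10}$$

For the Ising spin, and for the zeros of $\mathcal X$, the limit is therefore as follows.

- If $z<\sqrt2$, it is the coloured SLE₈(2φ) process $\chi_\varphi$.
- If $z=\sqrt2$, it is the spanning tree process $\chi_0$.
- If $z>\sqrt2$, then $\varphi=i\mu$ is imaginary. As $z\to\infty$, the probability that the limit has no sign change in an interval of length $\pi y/\mu$ tends to the bulk GOE gap probability for length $y$.

| Bias $z$ of the Ising process | Kernel, up to a factor | Model |
|---|---|---|
| $1$ | $\operatorname{sech}(T/2)$ | SLE₈(±1), Ising spin, Gaussian series |
| $\sqrt2$ | $T/\sinh T$ | SLE₈, spanning tree, Manin's Painlevé VI |
| $>\sqrt2$ | $\sin\mu T/\sinh T$ | kernel of the critical ensembles of [20] |
| $\to\infty$ | $\sin\pi x/\pi x$ | Gaudin–Mehta law |

### 1.2 Relation to existing literature

The Pfaffian structure of the Ising problem goes back to [5]. It was developed for coalescing and annihilating Brownian motions in [9, 26], and for general skip-free systems by Śniady [23]. For the Gaussian series it is due to Forrester [11] and to Matsumoto and Shirai [17]. FitzGerald, Tribe and Zaboronski [9] proved that the two point processes agree, and obtained sharp persistence asymptotics.

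In particular, the exponent (1.1) is already rigorous. Theorem 1.2(iii) is included to show how it arises from the renewal structure. Lemma 2.1 below is a version of known arguments [13, 23, 24], and the reduction to a determinant in Appendix B is obtained in [6] by the method of Tracy and Widom [25].

On the conformal side, Fomin [10] found the determinantal structure of spanning tree branches. Its relation to orthogonal random matrix ensembles is studied in [1, 2, 14]. Hitting probabilities of reflected Brownian motion serve as martingale observables for SLE₈ in [7, 16], and our observable is an obliquely reflected version of these.

Renewal decompositions of SLE appear in [8]. The combination of a Jacobi diffusion, a cosine Laplace transform and a nesting count is taken from work on conformal loop ensembles [19, 22]. Indeed, the step law in Theorem 1.2(ii) is, up to scale, the one found in [22] for CLE$_{16/3}$.

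To our knowledge, no connection between SLE and either Ising persistence or the zeros of $f$ was known. Theorem 1.2 also bears on the independent interval approximation used in the physics literature [3]. For the sech process, a renewal description becomes exact once each zero is allowed a stationary displacement.

### 1.3 Outline of the paper

Section 2 contains the main proofs, and Section 3 discusses what remains open. Appendix A treats the lattice chain. Appendix B derives the Fredholm determinant.

## 2 Loewner structure of the persistence process: proof strategy

The argument has five steps.

- Section 2.1 shows that a Karlin–McGregor property of a monotone map determines the law of its jumps.
- Section 2.2 builds SLE₈(2θ) from a stationary diffusion on $[0,1]$.
- Section 2.3 proves that $\Phi$ has the Karlin–McGregor property. This is the key step.
- Sections 2.4 and 2.5 match the jumps of $\Phi$ with cycles of the diffusion, and prove Theorems 1.1 and 1.2.
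- Section 2.6 solves a linear equation for the biased two-point function, and proves Theorem 1.3.

### 2.1 Monotone maps and Pfaffians

Let $\Psi$ be a random nondecreasing real function on an interval, and let $\Psi_1,\Psi_2,\dots$ be independent copies. We call $\Psi$ a *Karlin–McGregor map* if

$$\mathbb E\,h\big(\Psi(x_1),\dots,\Psi(x_n)\big)=\mathbb E\,h\big(\Psi_1(x_1),\dots,\Psi_n(x_n)\big)\tag{2.1}$$

for all points $x_i$ and all bounded measurable antisymmetric $h$. Put

$$A(x,x')=\mathbb E\operatorname{sgn}\big(\Psi_2(x')-\Psi_1(x)\big).$$

**Lemma 2.1.** Let $\Psi$ be a Karlin–McGregor map. Give its level sets independent $\pm1$ colours $\chi$ of mean $m$. For $x_1\le\dots\le x_{2n}$,

$$\mathbb E\prod_i\chi(x_i)=\operatorname{Pf}\big[1-(1-m^2)A(x_i,x_j)\big]_{i<j}.\tag{2.2}$$

For $m=0$, both sides equal the probability that $\Psi(x_{2i-1})=\Psi(x_{2i})$ for every $i$.

*Proof.* Let $\xi=1-m^2$ and $a_{ij}=\operatorname{sgn}(\Psi(x_j)-\Psi(x_i))$. Let $\mathsf S$ be the antisymmetric matrix with ones above the diagonal. All its principal Pfaffians equal $1$. The expansion of the Pfaffian of a sum [24] therefore gives

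$$\operatorname{Pf}(\mathsf S-\xi a)=\sum_{|I|\text{ even}}\xi^{|I|/2}(-1)^{\sum_{i\in I}i}\operatorname{Pf}a_I.\tag{2.3}$$

The function $\operatorname{Pf}[\operatorname{sgn}(y_j-y_i)]$ is antisymmetric in the $y_i$, and each of its monomials involves disjoint pairs. So (2.1) yields $\mathbb E\operatorname{Pf}a_I=\operatorname{Pf}A_I$. Consequently $\mathbb E\operatorname{Pf}(\mathsf S-\xi a)=\operatorname{Pf}(\mathsf S-\xi A)$.

Group the indices into consecutive blocks according to the value of $\Psi$. Then $\operatorname{Pf}a_I$ is $1$ if $I$ meets each block at most once, and $0$ otherwise. Hence (2.3) is the part even in $w=\sqrt\xi$ of

$$\prod_{\text{blocks }b}\Big(1+w\sum_{i\in b}(-1)^i\Big).$$

A block of even size contributes $1$. The blocks of odd size contribute $1-w$ and $1+w$ alternately, and their number $J$ is even. The product is thus $(1-w^2)^{J/2}=m^J=\mathbb E[\prod_i\chi(x_i)\mid\Psi]$.

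For $m=0$ this is the indicator that all blocks are even, which is the stated event. ∎

### 2.2 The Loewner chain of a Jacobi diffusion

Let $(Z_s)_{s\in\mathbb R}$ be the stationary solution in $[0,1]$ of

$$dZ=\big(1-(2+\theta)Z\big)\,ds+2\sqrt{Z(1-Z)}\,d\beta_s.\tag{2.4}$$

Pathwise uniqueness holds for this equation. The stationary law is $\mathrm{Beta}(\frac12,\frac{1+\theta}2)$, so $Z$ spends zero Lebesgue time at the endpoints.

**Lemma 2.2.** From any starting point, $Z$ almost surely reaches both endpoints. Let $H$ be the time it needs to go from $0$ to $1$ and back. Then $H/2$ has the law (1.7). For $\lambda<1-|\theta|$,

$$G(\lambda):=\mathbb Ee^{\lambda H/2}=\frac{2\cos\frac{\pi\theta}2}{\cos\frac{\pi\theta}2+\cos\big(\frac\pi2\sqrt{\theta^2+4\lambda}\big)}.\tag{2.5}$$

*Proof.* Take $\lambda<0$ and $a,b=\frac14(\theta\pm\sqrt{\theta^2+4\lambda})$. The functions

$$u_0(x)={}_2F_1(a,b;\tfrac12;x),\qquad u_1(x)={}_2F_1(a,b;\tfrac{1+\theta}2;1-x)$$

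are eigenfunctions of the generator of (2.4), with eigenvalue $-\lambda/2$. Both are continuous on $[0,1]$, and $u_i$ is smooth except at $1-i$. By Gauss's summation formula,

$$u_0(1)=\frac{\Gamma(\frac12)\Gamma(\frac{1-\theta}2)}{\Gamma(\frac12-a)\Gamma(\frac12-b)},\qquad u_1(0)=\frac{\Gamma(\frac12)\Gamma(\frac{1+\theta}2)}{\Gamma(\frac12+a)\Gamma(\frac12+b)}.$$

Let $H_i$ be the hitting time of $i$. Optional stopping gives $\mathbb E_xe^{\lambda H_1/2}=u_0(x)/u_0(1)$ and $\mathbb E_xe^{\lambda H_0/2}=u_1(x)/u_1(0)$. These ratios tend to $1$ as $\lambda\uparrow0$, so the hitting times are finite.

The strong Markov property and the reflection formula now give

$$G(\lambda)=\frac1{u_0(1)u_1(0)}=\frac{\cos(\pi\theta/2)}{\cos\pi a\,\cos\pi b},$$

which is (2.5). The product formula for the cosine turns this into

$$\prod_{j\text{ odd}}\frac{j(j-\theta)}{j(j-\theta)-\lambda}\cdot\frac{j(j+\theta)}{j(j+\theta)-\lambda}.$$

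This identifies the law, and extends the formula to $\lambda<1-|\theta|$. ∎

Now define

$$V=\int_{-\infty}^se^uZ_u\,du,\qquad O=V-e^s,\qquad W=O+e^sZ_s,\qquad r=\frac12\int_{-\infty}^se^{2u}Z_u(1-Z_u)\,du.\tag{2.6}$$

By recurrence, $s\mapsto r$ is an increasing homeomorphism of $\mathbb R$ onto $(0,\infty)$. We use either variable as a clock. We have $O\le W\le V$, and Itô's formula gives

$$dV=\frac{2\,dr}{V-W},\qquad dO=\frac{2\,dr}{O-W},\qquad dW=\frac{2\theta\,dr}{W-V}+2e^s\sqrt{Z(1-Z)}\,d\beta .$$

The last term has quadratic variation $8\,dr$, so (1.4) holds. Also $(V-W)^2/8$ solves the squared Bessel equation of dimension $(3+\theta)/2$. Thus (2.6) constructs SLE₈(2θ).

A shift of $s$ by $h$ multiplies lengths by $e^h$, so stationarity of $Z$ expresses scale invariance. Let $[-L_r,R_r]$ be the interval swallowed by time $r$.

**Lemma 2.3.** If $x>0$ is not yet swallowed, then $0<g_r(x)-V_r\le x$. The map $g_r$ sends $(R_r,\infty)$ onto $(V_r,\infty)$, and $R_r\le e^s$. Positive points are swallowed only when $Z=1$. The mirror statements hold on the negative axis, with $O$ in place of $V$ and $Z=0$ in place of $Z=1$.

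*Proof.* With $X=g_r(x)$,

$$X-V=x\exp\Big(-\int_0^r\frac{2\,dr'}{(X-W)(V-W)}\Big).\tag{2.7}$$

This gives the first claim. It also shows that $X=W$ forces $W=V$, that is, $Z=1$.

Start the Loewner equation backwards from any $v>V_r$. The distance to $V$ increases, so the solution extends to time $0$ and ends at a positive point. This proves surjectivity. Since $g_r(x)\ge x$, we get $R_r\le V_r\le e^s$. The negative side is identical. ∎

We record for later use that $U=e^{-s}(X-V)$ solves

$$\frac{dU}{ds}=-\frac{U(1+U)}{1+U-Z},\tag{2.8}$$

and that $x$ is swallowed exactly when $U$ reaches $0$.

### 2.3 A martingale of rank one

Put $\gamma=\theta/2$.

**Proposition 2.4.** All swallowing times are almost surely finite. For all $x_i,y_j>0$,

$$\mathbb E\det\big[\mathbf 1\{\tau_{x_i}<\tau_{-y_j}\}\big]_{i,j\le n}=\det\Big[\frac{\cos\pi\gamma}\pi\int_{x_i/y_j}^\infty\frac{u^{-1/2-\gamma}}{1+u}\,du\Big]_{i,j\le n}.\tag{2.9}$$

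*Proof.* On the open set $Y<\min(W,V)$, $X>\max(W,V)$, define the smooth function

$$F=\frac{\cos\pi\gamma}\pi\int_X^\infty f(u)\,du,\qquad f(u)=\Big(\frac{W-Y}{u-W}\Big)^{1/2}\Big(\frac{V-Y}{u-V}\Big)^{\gamma}\frac1{u-Y}.$$

*Step 1: bounds and limits.* For $W\le V$ we claim:

- (a) $0\le F\le1$;
- (b) $F\to1$ as $(X-W)/(W-Y)\to0$;
- (c) $F\to0$ as $(W-Y)/(V-Y)\to0$.

The function $F$ is invariant under translations and dilations. Normalize $Y=0$, $V=1$ and $W=w$. Then

$$F\le\frac{\cos\pi\gamma}\pi\int_1^\infty\Big(\frac w{u-w}\Big)^{1/2}(u-1)^{-\gamma}\frac{du}u .$$

The bound increases with $w$, equals $1$ at $w=1$, and tends to $0$ as $w\to0$. This proves (a) and (c).

For (b), normalize $W-Y=1$ and put $u=X+v$. The integrand converges to $v^{-1/2-\gamma}/(1+v)$, whose integral is $\pi/\cos\pi\gamma$. It is dominated by a constant multiple of this limit.

*Step 2: the drift vanishes.* The generator of $(X,Y,W,V)$, with $X=g_r(x)$ and $Y=g_r(-y)$, is

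$$\mathcal L=4\partial_W^2-2\theta c\,\partial_W+2c\,\partial_V+2a\,\partial_X-2b\,\partial_Y,$$

where $a=1/(X-W)$, $b=1/(W-Y)$ and $c=1/(V-W)$. For $f=f(X)$ we compute

$$\frac{\partial_Wf}f=\frac{a+b}2,\qquad\frac{4\partial_W^2f}f=3a^2+2ab-b^2,$$

$$\frac{(2c\,\partial_V+2a\,\partial_X-2b\,\partial_Y)f}f=b^2-a^2-2ab+2\gamma c(a+b).$$

Since $2\gamma=\theta$, these give $\mathcal Lf=2a^2f$. Therefore $\partial_X\mathcal LF=(\mathcal L-2a^2)\partial_XF=0$. As $\mathcal LF\to0$ when $X\to\infty$, we conclude that $\mathcal LF=0$.

Itô's formula applies also when $W=V$, since $F$ is smooth there and these times have measure zero. By (a), the process

$$M_r(x,y)=F\big(g_r(x),g_r(-y),W_r,V_r\big),$$

stopped at $\tau=\tau_x\wedge\tau_{-y}$, is a bounded continuous martingale.

*Step 3: the terminal value.* Suppose that $\tau=\infty$. When $Z=1$, Lemma 2.3 gives $X-W\le x$ and $W-Y\ge e^s$. When $Z=0$, it gives $W-Y\le y$ and $V-Y\ge e^s$. Both situations occur at arbitrarily large times. By (b) and (c), $M$ would have the limit points $1$ and $0$, contradicting martingale convergence. So $\tau<\infty$ almost surely.

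The two swallowing times differ, because $O<V$. Properties (b) and (c) then give

$$M_\infty(x,y)=\mathbf 1\{\tau_x<\tau_{-y}\}.$$

The initial value $M_0(x,y)$ is the entry on the right of (2.9). It tends to $1$ as $y\to\infty$ and to $0$ as $x\to\infty$. Hence every swallowing time is finite.

*Step 4: rank one.* In $\partial_Wf$ the factor $1/(u-Y)$ cancels, and we obtain

$$\partial_WF=\Big(\frac{\cos\pi\gamma}{2\pi}\int_X^\infty\frac{du}{(u-W)^{3/2}(u-V)^\gamma}\Big)\cdot\frac{(V-Y)^\gamma}{(W-Y)^{1/2}}=:\alpha_r(x)\,\eta_r(y).$$

Set $\alpha_r(x)=0$ for $r\ge\tau_x$, and $\eta_r(y)=0$ for $r\ge\tau_{-y}$. Then at all times

$$dM_r(x,y)=\sqrt8\,\alpha_r(x)\eta_r(y)\,dB_r .$$

Let $\mathbf M=[M_r(x_i,y_j)]$. The second-order term in Itô's formula for $\det\mathbf M$ is

$$4\,\partial_\epsilon^2\det(\mathbf M+\epsilon\,\alpha\eta^{\mathsf T})\big|_{\epsilon=0}\,dr .$$

It vanishes, since a determinant is affine along any direction of rank one. So $\det\mathbf M$ is a bounded martingale. Comparing its initial and terminal values gives (2.9). ∎

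The events $\{\tau_x<\tau_{-y}\}$ and $\{\Phi(x)<y\}$ coincide. Thus (2.9) says that the antisymmetrized laws of $(\Phi(x_i))_i$ and of $(\Phi_i(x_i))_i$ have the same distribution function. Hence $\Phi$ is a Karlin–McGregor map.

By the case $n=1$, the variable $x/\Phi(x)$ has density proportional to $u^{-1/2-\gamma}/(1+u)$. Its Mellin transform is

$$\mathbb E\big(x/\Phi(x)\big)^{i\omega}=\frac{\cos\pi\gamma}{\cos\pi(\gamma-i\omega)},$$

with squared modulus $(1+\cos\pi\theta)/(\cosh2\pi\omega+\cos\pi\theta)$. By (1.3), half the logarithm of the ratio of two independent copies has density $K_\theta$. Therefore

$$A(e^{2T},e^{2T'})=2\int_0^{T'-T}K_\theta .\tag{2.10}$$

### 2.4 Cycles, crossings and the proof of Theorem 1.1

Let $\dots<S_0\le0<S_1<\dots$ be the times, in the clock $s$, at which $Z$ reaches $0$ for the first time after a visit to $1$. Let $S_n'$ be the first visit to $1$ after $S_n$.

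The sequence $(S_n)$ is a stationary renewal process with steps distributed as $H$. For $n\ge1$, the paths of $Z$ on the *cycles* $[S_n,S_{n+1}]$ are independent and identically distributed.

**Lemma 2.5.** Almost surely, new negative points are swallowed during every $[S_n,S_n')$, and new positive points during every $[S_n',S_{n+1})$. The crossing points are $x_n=R_{S_n}$, and they accumulate only at $0$ and $\infty$.

*Proof.* By Proposition 2.4 and scaling, $\tau_{\pm\epsilon}\downarrow0$ almost surely as $\epsilon\downarrow0$. This holds for every $\theta$.

At a stopping time with $W=V$, the increments of $(W,V)$ drive a new SLE₈(2θ), by the strong Markov property of the Bessel process. By the surjectivity in Lemma 2.3, new positive points are then swallowed before $Z$ can reach $0$.

At a stopping time with $W=O<V$, the drift of $W$ is bounded until $V-W$ has halved. By Girsanov's theorem, the increments of $W$ are locally equivalent in law to $\sqrt8B$, which is the case $\theta=0$. So new negative points are swallowed before $Z$ reaches $1$.

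Apply these facts at the first visits to $0$ and to $1$ after each rational time. This proves the first claim.

By Lemma 2.3, every $x\in(R_{S_n},R_{S_{n+1}}]$ is swallowed during $[S_n',S_{n+1})$. No negative point is swallowed in that period, so $\Phi(x)=L_{S_n'}$. These values increase strictly with $n$. Finally $R_{S_n}\le e^{S_n}\to0$ as $n\to-\infty$, and $R_{S_n}\to\infty$ as $n\to\infty$ by Proposition 2.4. ∎

*Proof of Theorem 1.1.* The Pfaffian formula in (i) follows from Lemma 2.1 and (2.10). Formula (1.6) then follows from Proposition B.1. Part (ii) is proved in Appendix A.

For (iii) we use the theorem of Matsumoto and Shirai [17, Section 2.4]. For $-1<\zeta_1<\dots<\zeta_{2n}<1$, it states that

$$\mathbb E\prod_i\operatorname{sgn}f(\zeta_i)=\operatorname{Pf}\Big[\frac2\pi\arcsin\frac{\sqrt{(1-\zeta_i^2)(1-\zeta_j^2)}}{1-\zeta_i\zeta_j}\Big]_{i<j}.$$

Substitute $\zeta=\tanh(T/2)$. For $T\ge0$,

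$$\frac2\pi\arcsin\operatorname{sech}\frac T2=\frac4\pi\arctan e^{-T/2}=1-2\int_0^TK_{1/2}.\tag{2.11}$$

So $\operatorname{sgn}\mathcal X$ and $\chi_{1/2}$ have the same even moments, and the odd moments of both vanish. Both are step functions with no fixed jump, so they have the same law.

The zeros of $\mathcal X$ are almost surely simple, by Bulinskaya's lemma, so they are its sign changes. When $m=0$, the colour changes at each crossing point independently with probability $1/2$. ∎

### 2.5 The renewal structure: proof of Theorem 1.2

*Part (i).* Put $\Sigma_n=S_n/2$. By Lemma 2.2 its steps have the law (1.7), and by Lemmas 2.3 and 2.5 we have $T_n\le\Sigma_n$. Define

$$\Delta(T)=\#\{n:T_n\le T<\Sigma_n\}.$$

Then (1.8) is an identity. Joint stationarity follows from that of $Z$.

It remains to bound $\Delta(0)=\#\{n\ge1:x_n\le1\}$. Let $\varrho_n$ be the supremum of the values of $U$ at time $S_n$ for which the solution of (2.8) reaches $0$ by time $S_{n+1}$. This variable depends only on the $n$th cycle, and it is positive by Lemma 2.5.

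Suppose that $\Delta(0)>2k+1$. Then the point $1$ is still unswallowed at time $S_{2k+1}$. By Lemma 2.3, for $1\le n\le2k$,

$$\varrho_n\le U_{S_n}\le e^{-S_n}\le e^{-(S_n-S_1)}.$$

Fix $a>0$. Either $S_{k+1}-S_1\le a$, or $\varrho_n\le e^{-a}$ for all $k<n\le2k$. So for any $b>0$,

$$\mathbb P(\Delta(0)>2k+1)\le e^{ab}\big(\mathbb Ee^{-bH}\big)^k+\mathbb P(\varrho_1\le e^{-a})^k.$$

Choosing $a$ and $b$ large makes both bases as small as we like. Thus $\Delta(0)$ has all exponential moments.

*Part (ii).* Take $\theta=1/2$, and keep each index $n$ independently with probability $1/2$. By Theorem 1.1(iii), the retained $T_n$ have the law of the zeros of $\mathcal X$. The retained $\Sigma_n$ form a stationary renewal process with step transform

$$\frac G{2-G}=\frac{\cos(\pi/4)}{\cos\big(\pi\sqrt{1/16+\lambda}\big)}=\prod_{j\text{ odd}}\frac{4j^2-1}{4j^2-1-16\lambda}.$$

The new discrepancy is nonnegative and at most $\Delta$.

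*Part (iii).* Let $N$ and $N'$ count the points $T_n$ and $\Sigma_n$ in $(0,\ell]$. The probability in question is $\mathbb Ep^{N+1}$.

The function $G$ increases from $0$ to $\infty$ on $(-\infty,1-|\theta|)$. So the equation $pG(\lambda)=1$ has a unique root $\lambda(p)$, which is continuous in $p$. By (2.5), this root is (1.9). The key renewal theorem, applied to the step law tilted by $pe^{\lambda(p)T}$, shows that $e^{\lambda(p)\ell}\,\mathbb Ep^{N'}$ has a finite positive limit.

By (1.8), the difference $N-N'$ has exponential moments of every order, bounded uniformly in $\ell$. For any $v>1$, Hölder's inequality therefore gives

$$C^{-1}\big(\mathbb Ep^{N'/v}\big)^v\le\mathbb Ep^N\le C\big(\mathbb Ep^{vN'}\big)^{1/v},$$

with $C$ independent of $\ell$. Take logarithms, divide by $\ell$, let $\ell\to\infty$, and then let $v\downarrow1$. ∎

### 2.6 Biasing the number of flips: proof of Theorem 1.3

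We may assume $z\ne1$. Write $\sigma=\chi_\theta$, $K=K_\theta$ and $p_\pm=(1\pm z)/2$, and set

$$c(T)=\operatorname{sgn}T-2\int_0^TK.$$

This function decays exponentially.

*Step 1: the biased process is Pfaffian.* Take a partition $-\ell=v_0<\dots<v_N=\ell$ whose nodes include the observation points $u_1<\dots<u_{2n}$. Put

$$w=\prod_{i=1}^N\big(p_++p_-\sigma(v_{i-1})\sigma(v_i)\big).$$

This is $z$ raised to the number of sign changes seen on the partition. By Theorem 1.2, $\mathcal N_\ell$ has all exponential moments. Hence $w\to z^{\mathcal N_\ell}$ in $L^1$ as the mesh tends to zero.

Give the two ends of the $i$th subinterval separate labels $i$ and $i'$. Order all labels along the line, inserting the $u_j$ between pairs. Let $C$ be the antisymmetric matrix of two-point functions of these labels. Moving an adjacent pair is an even permutation, so (1.5) gives

$$\mathbb E\Big[w\prod_j\sigma(u_j)\Big]=p_-^N\operatorname{Pf}\Big(C+\frac{p_+}{p_-}J\Big).$$

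Here $J_{ii'}=-J_{i'i}=1$, and the other entries of $J$ vanish.

Divide by $\mathbb Ew>0$ and take the Schur complement onto the labels $u_j$. This shows that the weighted $2n$-point function is the Pfaffian of the weighted two-point functions. The property passes to the limit of fine mesh. It is therefore enough to find the two-point function.

*Step 2: a linear equation.* Fix distinct interior nodes $x$ and $y$. Let

$$d(u)=\operatorname{sgn}(u-y)\,\frac{\mathbb E[w\,\sigma(y)\sigma(u)]}{\mathbb Ew}.$$

Write $f_i,f_i'$ for the values of $c(\cdot-x)$ at the two ends of the $i$th subinterval, and $d_i,d_i'$ for those of $d$. Values are taken from inside the subinterval.

Expand $w$, and expand each resulting Pfaffian along the row of $x$. To restore the missing $i$th factor of $w$, use the identity $z\sigma=(p_++p_-\sigma\sigma')(p_+\sigma-p_-\sigma')$, valid for $\sigma,\sigma'=\pm1$. We obtain

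$$-d(x)=c(y-x)+\frac{p_-}z\sum_i\Big[f_i'(p_+d_i-p_-d_i')-f_i(p_+d_i'-p_-d_i)\Big].$$

The bracket equals

$$p_+(f_i'-f_i)(d_i+d_i')-(f_i'd_i'-f_id_i).$$

As the mesh tends to zero, the first term sums to $-4p_+\int_{-\ell}^\ell K(x-u)d(u)\,du$. The second telescopes, except for the jump of $c(\cdot-x)$ at $x$ and the jump of $d$ at $y$. This gives

$$\sum_i(f_i'd_i'-f_id_i)=\mathcal B(x)-2d(x)-2c(y-x),$$

where $\mathcal B(x)=c(\ell-x)d(\ell)-c(-\ell-x)d(-\ell)$.

Now use $z+2p_-=1$ and $4p_+p_-=1-z^2$. For the weight $z^{\mathcal N_\ell}$, we find

$$d(x)-(1-z^2)\int_{-\ell}^\ell K(x-u)\,d(u)\,du=c(x-y)+p_-\mathcal B(x).\tag{2.12}$$

*Step 3: infinite volume.* Let $\Pi$ be multiplication by $\mathbf 1_{[-\ell,\ell]}$. Since $0\le\widehat K\le1$, the self-adjoint operators $1-(1-z^2)\Pi K\Pi$ on $L^2(\mathbb R)$ are bounded below by $\min(1,z^2)$. They converge strongly to $1-(1-z^2)K$, so their inverses converge strongly too.

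Because $|d(\pm\ell)|\le1$, the term $\Pi\mathcal B$ tends to zero weakly in $L^2$, and also pointwise. Thus $\Pi d$ converges weakly to $(1-(1-z^2)K)^{-1}c(\cdot-y)$. Inserting this into (2.12) upgrades the convergence to pointwise convergence.

We have $\widehat c(\omega)=2i(1-\widehat K(\omega))/\omega$. By (1.3) and (1.10),

$$\frac{1-\widehat K_\theta}{1-(1-z^2)\widehat K_\theta}=\frac{\cosh\pi\omega-1}{\cosh\pi\omega-1+z^2(1+\cos\pi\theta)}=1-\widehat K_\varphi .$$

The limit of $d(x)$ is therefore $\operatorname{sgn}(x-y)-2\int_0^{x-y}K_\varphi$. Odd moments vanish by symmetry, so the convergence is proved. For real $\varphi$, Theorem 1.1(i) identifies the limit as $\chi_\varphi$.

*Step 4: large bias.* The limit process has a Lipschitz two-point function. Its expected number of sign changes along partitions of a bounded interval is therefore bounded, so it has a version that is a step function. Proposition B.1 applies to this version.

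For $\varphi=i\mu$, as $\mu\to\infty$,

$$\frac\pi\mu K_{i\mu}\Big(\frac{\pi x}\mu\Big)=\coth\Big(\frac{\pi\mu}2\Big)\frac{\sin\pi x}{\mu\sinh(\pi x/\mu)}\longrightarrow\frac{\sin\pi x}{\pi x}$$

locally uniformly. The gap probability thus converges to the Fredholm determinant of the even part of the sine kernel. This is Gaudin's formula for the GOE [18]. ∎

## 3 Conclusion

The flips of the boundary Ising spin and the real zeros of the Gaussian series can be generated by one scalar diffusion together with the deterministic Loewner flow. In the conformal clock $s$ the process regenerates, and all its memory lies in the change of variables back to physical time. The DHP formula is the equation $pG(\lambda)=1$ for one cycle. The Bonnet parameter $\theta$ is half the weight of the SLE force point.

Three questions remain open.

1. Our identifications hold in law. We have not constructed the diffusion $Z$ directly from the spin dynamics or from the Gaussian coefficients.
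2. Dornic and Conte ask whether a degeneration connects persistence to the Tracy–Widom laws of random growth. Theorem 1.3 gives a probabilistic degeneration to the bulk GOE law, but not to the edge law. A time-dependent bias is a natural candidate for the latter.
3. We obtain no exact exponent for diffusion in dimensions other than two.

## Appendix A. The scaling limit of the boundary spin

We prove Theorem 1.1(ii). At rate one, each site of $\{0,1,2,\dots\}$ adopts the colour of a uniformly chosen neighbour. Trace the colour of site $0$ at time $t$ back to its initial site $\Psi(t)$. The backward path has the law of $|Y|$, where $Y$ is a rate-one simple random walk on $\mathbb Z$.

Backward paths are independent until they meet, and they cannot cross without meeting. So $\Psi$ is nondecreasing. Its level sets carry independent colours of law $\nu$.

*The Karlin–McGregor property.* Couple the coalescing paths from $(0,t_1),\dots,(0,t_n)$ with independent ones, up to the first meeting of any two. If no meeting occurs, the endpoints agree. If one occurs, an antisymmetric function of the coalescing endpoints vanishes. For the independent paths its conditional expectation vanishes too, because the two paths that meet are exchangeable from then on. This proves (2.1).

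*Void probabilities.* Let $\mathsf N,\mathsf N'$ be independent standard normal variables. For $t<t'$, the central limit theorem gives

$$A(\Lambda t,\Lambda t')\longrightarrow\mathbb E\operatorname{sgn}\big(\sqrt{t'}|\mathsf N'|-\sqrt t|\mathsf N|\big)=1-\frac4\pi\arctan\sqrt{t/t'}.$$

By (2.11), this equals (2.10) with $\theta=1/2$, $t=e^T$ and $t'=e^{T'}$. Consider the jumps of $T\mapsto\Psi(\Lambda e^T)$. By Lemma 2.1, the probability that they avoid a given finite union of bounded intervals converges to the corresponding probability for $(T_n)$.

*Intensities.* Lemma 2.1 gives $\mathbb P(\Psi(t)\ne\Psi(t'))=A(t,t')$. Refining partitions shows that the jump intensity of $\Psi$ is $\partial_{t'}A(t,t')|_{t'=t}$.

Let $P_j=\mathbb P(Y_t=j)$. Since $\partial_t\mathbb P(|Y_t|>j)=P_j-P_{j+1}$, this intensity equals

$$P_0(P_0-P_1)+2\sum_{j\ge1}P_j(P_{j-1}-P_{j+1})=P_0(P_0+P_1)\sim\frac1{\pi t}.$$

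By (2.10), the intensity of $(T_n)$ is $2K_{1/2}(0)=1/\pi$. Thus the expected counts converge as well.

Kallenberg's theorem [12] states that point processes on the line converge in law to a simple point process if their expected counts on bounded intervals, and their void probabilities on finite unions of such intervals, converge to those of the limit. So the jumps of $\Psi(\Lambda e^T)$ converge to $(T_n)$. Attaching independent colours gives convergence of the coloured step functions. ∎

## Appendix B. The persistence probability as a Fredholm determinant

**Proposition B.1.** Let $\sigma$ be a Pfaffian spin process with smooth even kernel $k$, whose paths are step functions. The probability that $\sigma$ is constant on a given interval of length $\ell$ is $\operatorname{Det}(1-k_\ell^+)$.

*Proof.* Take the interval $[-\ell/2,\ell/2]$. Put $h=\ell/2n$ and $u_j=(j-\frac12)h$. We compute the limit of

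$$I_n=\mathbb E\prod_{j=1}^n\sigma(-u_j)\sigma(u_j)$$

in two ways.

*Probabilistic limit.* Consider finitely many disjoint subintervals. By (1.5), the probability that $\sigma$ differs at the two ends of each of them is a smooth function of the ordered endpoints. It vanishes when any subinterval degenerates, so it is bounded by a constant times the product of the lengths. By refining partitions and Fatou's lemma, the factorial moment measures of the jumps have bounded densities. Given their number, the jumps therefore have an absolutely continuous joint law.

The product in $I_n$ has one factor for each jump. That factor is a square wave of mean zero and period $2h$, evaluated at the position of the jump. By the Riemann–Lebesgue lemma, configurations with at least one jump contribute $o(1)$. So $I_n$ tends to the probability of no jump.

*Analytic limit.* Let $c(T)=\operatorname{sgn}T-2\int_0^Tk$. In the basis of even and odd vectors, the matrix in (1.5) is block off-diagonal. Hence

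$$I_n=\det\big[c(u_j+u_i)+c(u_j-u_i)\big]_{i,j\le n},$$

where the overall sign is fixed by the case $k=0$.

Write $\kappa_i(v)=k(v+u_i)+k(v-u_i)$ and $\mathsf E_{ij}=1+\operatorname{sgn}(j-i)$. The last matrix equals $(1-\mathsf H)\mathsf E$, where $\mathsf H$ is defined by

$$\mathsf H_{ij}+2\sum_{l<j}\mathsf H_{il}=2\int_0^{u_j}\kappa_i .$$

Put $\epsilon_{ij}=\mathsf H_{ij}-h\kappa_i(u_j)$. Then $\epsilon_{i1}=O(h^2)$, and the trapezoidal rule gives $\epsilon_{ij}+\epsilon_{i,j-1}=O(h^3)$. So $\epsilon_{ij}=O(h^2)$ uniformly.

Since $\det\mathsf E=1$, we have $I_n=\det(1-\mathsf H)$. Expand in principal minors and use Hadamard's bound for domination. This shows that $I_n$ converges to the Fredholm series of $\operatorname{Det}(1-k_\ell^+)$. ∎
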